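\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Size and smoothness of the singular set]{On the size and smoothness of the singular set\\ in an optimal partition problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
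We consider partitions of a domain in $\R^n$ into $N$ cells that minimize the sum of the first Dirichlet eigenvalues. In a $C^{1,1}$ domain we prove that the $r$-neighborhood of the singular set has volume at most $CN^{2/n}r^2$, up to the boundary, and that this order is attained. In any domain we prove that, apart from a set of Hausdorff dimension at most $n-3$, blowups are unique and the singular set is covered by countably many $C^\infty$ manifolds of dimension $n-2$. The second result also holds for harmonic maps from smooth Riemannian manifolds into homogeneous trees, where it is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Optimal partition problem}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected open set. We study the problem
\begin{equation}\label{problem}
\min\Big\{\sum_{k=1}^N\lambda_1(\Omega_k)\ :\ \Omega_1,\dots,\Omega_N\subset\Omega\text{ open and pairwise disjoint}\Big\}.
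\end{equation}
Put $\lambda_k=\lambda_1(\Omega_k)$ and $\lambda_M=\max_k\lambda_k$. The $L^2$-normalized first eigenfunctions, extended by zero, form a map $u=(u_1,\dots,u_N)$ into the tree $\Sigma_N\subset\R^N$ made of the nonnegative coordinate half-axes. We call the $u_k$ \emph{phases}. The intrinsic distance of $\Sigma_N$ is $d(a,b)=\sum_k|a_k-b_k|$.

\begin{theorem}[Conti--Terracini--Verzini \cite{CTV1,CTV2}, Caffarelli--Lin \cite{CL}]\label{known}
Problem \eqref{problem} has a solution with connected cells $\Omega_k=\{u_k>0\}$. The map $u$ is locally Lipschitz, and it minimizes the sum of the Rayleigh quotients of the components in $H^1_0(\Omega,\Sigma_N)$. The distributions $\nu_k=\Delta u_k+\lambda_ku_k$ satisfy $0\le\nu_k\le\sum_{j\ne k}\nu_j$ in $\Omega$.
\end{theorem}

We refer to any such $u$ as an \emph{optimal map}.

\subsection{Free interface}
\begin{definition}\label{singdef}
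A zero $x$ of $u$ is \emph{regular} if only two phases $u_i,u_k$ are present near $x$ and $\nabla(u_i-u_k)(x)\ne0$. The remaining zeros form the \emph{singular set} $\cS=\cS(u)$.
\end{definition}

The set $\cS$ is relatively closed and contains every point where three or more cells meet. Its basic examples are the following.

\begin{definition}
Let $m\ge3$. A \emph{cylinder of order $m$} is a map $p:\R^n\to\Sigma_N$ such that, in some Euclidean coordinates $(y,z)\in\R^{n-2}\times\mathbf C$, we have $|p|=a|\re z^{m/2}|$ with $a>0$, each of the $m$ sectors carries one phase, and adjacent sectors carry different phases. Its \emph{spine} is $\{z=0\}$.
\end{definition}

Caffarelli and Lin \cite{CL} showed that $\cS$ has dimension at most $n-2$. Alper \cite{Al} proved that $\cS$ is countably $(n-2)$-rectifiable and that $\cL^n(B_r(\cS)\cap K)\le C(u,K)r^2$ for compact $K\subset\Omega$. See \cite{De,BD} for extensions to maps into buildings. Ognibene and Velichkov studied the interface at $\partial\Omega$ in \cite{OV1}. In \cite{OV2} they proved that the points of frequency $3/2$ form a $C^{1,\alpha}$ manifold of dimension $n-2$, along which the blowups are cylinders of order $3$. De Silva, Savin and Shahgholian treated triple junctions in a more general setting \cite{DSS1}, as well as tetrahedral junctions \cite{DSS2}.

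For junctions of order $m\ge4$, the closest result we know is due to Krummel and Wickramasekera \cite{KW}. It concerns two-valued harmonic functions, which corresponds to $\lambda_k=0$, and gives unique blowups at $\cH^{n-2}$-almost every branch point. Higher regularity of branch sets has been studied where the frequency is minimal or locally constant \cite{Kr,LPZ}.

\subsection{Main results}
Our first result extends Alper's estimate to the boundary and finds the true order of its constant.

\begin{theorem}\label{main1}
There are $c,C>0$ depending only on $n$ such that the following hold for every optimal map.
\begin{enumerate}[(a)]
\item If $N\ge N_0(\Omega)$, then $c(N/|\Omega|)^{2/n}\le\lambda_M\le C(N/|\Omega|)^{2/n}$.
\item If $B_{2R}(x)\subset\Omega$, $R\ge C\lambda_M^{-1/2}$ and $0<r\le\lambda_M^{-1/2}$, then both
\[
r^{-2}\cL^n\big(B_r(\cS)\cap B_R(x)\big)\quad\text{and}\quad\cH^{n-2}\big(\cS\cap B_R(x)\big)
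\]
lie between $c\lambda_MR^n$ and $C\lambda_MR^n$.
\item If $\partial\Omega$ is $C^{1,1}$, then for all $N$ and all $r>0$,
\[
\cL^n\big(B_r(\cS)\cap\Omega\big)\le C_\Omega N^{2/n}r^2,\qquad \cH^{n-2}(\cS)\le C_\Omega N^{2/n}.
\]
Moreover $\cH^{n-2}(\cS)\ge c_\Omega N^{2/n}$ for $N\ge N_0(\Omega)$. Here $c_\Omega,C_\Omega>0$ depend only on $\Omega$.
\end{enumerate}
\end{theorem}

The lower bounds hold already for the set where three or more cells meet. Our second result improves rectifiability in two ways. The $C^1$ manifolds become $C^\infty$, and the exceptional null set loses a full dimension.

\begin{theorem}\label{main2}
Let $u$ be an optimal map. There is a locally finite decomposition $\cS=\cS_*\cup\bigcup_{m\ge3}\cS_m$ with the following properties.
\begin{enumerate}[(i)]
\item $\cS_*$ has Hausdorff dimension at most $n-3$, and is countable if $n=3$.
\item Each $x\in\cS_m$ has a neighborhood in which $\cS_m$ is contained in a $C^\infty$ submanifold of dimension $n-2$. There is a cylinder $Q_x$ of order $m$, with spine through $0$, such that
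\[
d\big(u(x+h),Q_x(h)\big)=O(|h|^{m/2+\beta})\quad\text{for every }\beta<1.
\]
\item $\cS_3$ is the set of points of frequency $3/2$, and it is a $C^\infty$ submanifold.
\item As $r\to0$, the measures $(\pi r^2)^{-1}\cL^n\llcorner B_r(\cS)$ converge weakly in $\Omega$ to $\cH^{n-2}\llcorner\cS$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main3}
Assertions (i) and (ii) hold for nonconstant locally energy minimizing maps from a connected smooth Riemannian $n$-manifold into $\Sigma_N$. For every closed set $F\subset\R^{n-2}$ there are a smooth metric on $\R^n$ and such a map into $\Sigma_3$ with $\cS=F\times\{0\}$.
\end{theorem}

Thus, for smooth metrics, the inclusion in (ii) cannot be replaced by an equality, even up to a null set. The dimension in (i) is attained by the harmonic function $x_1x_2x_3$, regarded as a map into $\Sigma_2$.

\subsection{Strategy of the proof}
We linearize at cylinders, following Simon \cite{Si} and \cite{KW}. As in \cite{DSS1,DSS2}, concentration at the spine is excluded by the subharmonicity of the distance between two solutions, which goes back to \cite{GS}.

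For $m\ge4$ the linearized problem has solutions that split the junction, so the excess need not decay. Instead we use a three-annulus argument to follow the ratio of the excesses at consecutive scales. The excess first decays, then stalls, then grows. Where it stalls, the points that do not go on to grow lie near an $(n-3)$-plane. This gives a Lipschitz packing estimate, which replaces the Reifenberg theorem in the frequency-drop induction of Naber and Valtorta \cite{NV}. The argument allows Lipschitz coefficients, so it applies at $\partial\Omega$ after a reflection. A surgery argument supplies a doubling bound at scale $\lambda_M^{-1/2}$ that is independent of $N$. In the plane, related uniform bounds on cells appear in recent work of Cen \cite{Ce}.

For smoothness we repeat the linearization around approximate solutions of increasing order, and discard a set of dimension $n-3$ at each step. This scheme is modeled on the work of Figalli--Serra \cite{FS} and Franceschini--Zato\'n \cite{FZ} on the obstacle problem. The ratio of excesses takes the place of their monotonicity formulas.

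\subsection{Future directions}
We do not prove that, in the Euclidean problem, $\cS$ is a manifold outside a \emph{closed} set of dimension $n-3$. By Theorem \ref{main3}, a proof would have to use more than the smoothness of the metric. A similar question for $\mathbf Z_2$-harmonic spinors is raised in \cite{LPZ}. We also leave open the uniqueness of blowups at general points of $\cS_*$.

\subsection{Plan of the article}
\begin{itemize}
\item Section \ref{sec:pre} introduces a class of maps and proves its compactness.
\item Section \ref{sec:lin} carries out the linearization.
\item Section \ref{sec:size} proves the local size estimate.
\item Sections \ref{sec:rect} and \ref{sec:smooth} give the structure of $\cS$ to first order and to all orders.
\item Section \ref{sec:final} deduces Theorems \ref{main1}, \ref{main2} and \ref{main3}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

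We write $\|\cdot\|_B$ for the norm of $L^2(B)$. A \emph{dyadic} number is an integer power of $2$.

\subsection{A class of stationary maps}
Let $A=(a^{il})$ be a symmetric matrix field and $V_1,\dots,V_N$ functions, with $\|A-I\|_\infty$, $\operatorname{Lip}A$ and $\|V_k\|_\infty$ at most $\kappa$. Put $L_k=\dv(A\nabla\,\cdot\,)+V_k$.

\begin{definition}
A continuous $H^1_{loc}$ map $u$ into $\Sigma_N$ is a \emph{$\kappa$-solution} if
\begin{equation}\label{ineq}
0\le L_ku_k\le\sum_{j\ne k}L_ju_j\quad\text{for every }k,
\end{equation}
and if for all compactly supported Lipschitz vector fields $X$,
\begin{equation}\label{stat}
\Big|\int2a^{il}\,\partial_lu\cdot\partial_ju\,\partial_iX^j-\langle A\nabla u,\nabla u\rangle\dv X\Big|\le\kappa\int|X|\,(|\nabla u|^2+|u|^2).
\end{equation}
\end{definition}

By \eqref{ineq}, $L_ku_k=0$ in $\{u_k>0\}$. Testing with $\varphi(u_k-\varepsilon)^+$ and letting $\varepsilon\to0$ gives
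\begin{equation}\label{energy}
\int\langle A\nabla u,\nabla(\varphi u)\rangle=\int\varphi\sum_kV_ku_k^2\qquad(\varphi\in C_c^{0,1}).
\end{equation}
The functions $u_k$ and $|u|$ are subsolutions, so they satisfy the usual local sup bounds and Caccioppoli inequalities. Where only two phases are present, their difference solves a linear equation with bounded potential and is $C^1$. So Definition \ref{singdef} applies.

\subsection{Frequency and doubling}
Let $T_x=A(x)^{1/2}$ and $u^x(\xi)=u(x+T_x\xi)$. This is a $C\kappa$-solution whose matrix $A^x$ equals $I$ at $0$. With $\mu=\langle A^x\xi,\xi\rangle/|\xi|^2$, set
\[
H=\int_{\partial B_r}\mu|u^x|^2,\qquad D=\int_{B_r}\Big(\langle A^x\nabla u^x,\nabla u^x\rangle-\sum_kV_k^x(u^x_k)^2\Big),
\]
and $\Theta(x,r)=e^r(1+rD/H)-1$.

Fix a small $\kappa_0(n)>0$. Let $\cF(\Lambda)$ be the class of $\kappa_0$-solutions in $B_{10}$, for any $N$, with $0<\|u\|_{B_{10}}\le\Lambda\|u\|_{B_1}$. Through Section \ref{sec:size}, constants depend only on $n$, $\Lambda$ and the indicated parameters. They never depend on $N$.

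\begin{lemma}\label{freq}
Let $u\in\cF(\Lambda)$ and $x\in B_3$. Then $\Theta(x,\cdot)$ is nondecreasing on $(0,6]$. For $r\le1$,
\[
-1<\Theta(x,r)\le C,\qquad\|u\|_{B_{2r}(x)}\le C\|u\|_{B_r(x)},\qquad\|u\|_{B_{10}}\le C\|u\|_{B_1(x)}.
\]
\end{lemma}

\begin{proof}
We follow Garofalo and Lin \cite{GL}. Assume $x=0$ and $A(0)=I$. The inequality $\int_{B_r}|u|^2\le C(rH+r^2\int_{B_r}|\nabla u|^2)$ shows that $D+H/r$ is comparable to $\int_{B_r}|\nabla u|^2+H/r$. By \eqref{energy}, $D=\int_{\partial B_r}u\cdot\partial_Au$ for a.e.\ $r$, where $\partial_A$ is the conormal derivative. Differentiate $H$, and use \eqref{stat} with $X=\mu^{-1}A\xi$ cut off at $\partial B_r$. This gives
\[
H'=\frac{n-1}rH+2D+O(\kappa H),\qquad
D'=\frac{n-2}rD+2\int_{\partial B_r}\frac{|\partial_Au|^2}\mu+O\Big(\kappa\Big(D+\frac Hr\Big)\Big).
\]
By Cauchy--Schwarz, $(rD/H)'\ge-C\kappa(1+rD/H)$ wherever $H>0$. So $\Theta$ is monotone there if $C\kappa_0\le1$. Also
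\[
(\log r^{1-n}H)'=2D/H+O(\kappa).
\]
If $H(r)=0$, then $u=0$ in $B_r$ by \eqref{energy}. Hence $H>0$ on $[5,6]$, and by the last identity $H$ cannot vanish at a smaller radius. Integrating the identity over $[5,6]$ bounds $\Theta(x,5)$ in terms of $\Lambda$. Integrating it over smaller radii gives the other estimates.
\end{proof}

We put $\gamma(x)=\Theta(x,0^+)$. When $\kappa=0$, the equality case of Cauchy--Schwarz shows that if $rD/H$ is constant on $(0,r_0)$, then $u$ is homogeneous of that degree in $B_{r_0}(x)$.

\subsection{Clearing and compactness}
The next lemma is a version of a result of Sun \cite{Su}.

\begin{lemma}\label{clear}
Let $u\in\cF(\Lambda)$, $B_{4r}(x)\subset B_3$ and $r\le1/2$. If $\sup_{B_{2r}(x)}u_k\le c_0\sup_{B_{2r}(x)}|u|$, then $u_k=0$ in $B_r(x)$. At most $C$ phases are present in $B_r(x)$.
\end{lemma}

\begin{proof}
Rescale so that $x=0$, $r=1$ and $\sup_{B_2}|u|=1$. Let $y\in B_{3/2}$ and $s\le1/4$. By doubling and the sup bound, there are $a,c_1>0$ such that $|u|\ge c_1s^a$ on a fixed fraction of $B_s(y)$. If $u_k\le t<c_1s^a$ in $B_{2s}(y)$, then $u_k$ vanishes on this fraction. For small $s$, the weak Harnack inequality for $t-u_k$ then gives $u_k(y)\le(1-c)t$.

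So a bound $u_k\le t$ improves to $u_k\le(1-c)t$ when the radius of the ball is reduced by $2(2t/c_1)^{1/a}$. Start from $t=c_0$ in $B_{3/2}$. The losses of radius sum to less than $1/2$ if $c_0$ is small, and the first claim follows. By the sup bound and doubling, every phase present in $B_1$ therefore has $\|u_k\|_{B_3}\ge c\|u\|_{B_3}$. This gives the second claim.
\end{proof}

Let $u_{x,r}$ be the multiple of $u^x(r\,\cdot)$ with $\|u_{x,r}\|_{B_1}=1$.

\begin{lemma}\label{compact}
Let $u^j\in\cF(\Lambda)$, $x_j\in B_2$, $r_j\to0$ and $v_j=(u^j)_{x_j,r_j}$. After relabeling the phases, a subsequence converges in $H^1(B_{20})$ to a $0$-solution $v$ that vanishes on no ball. Every limit in $B_{20}$ of points of $\cS(v_j)$ lies in $\cS(v)$.
\end{lemma}

\begin{proof}
In $B_{30}$ the number of phases and the $H^1$ norms are bounded. A weak limit $v$ inherits the doubling property and satisfies \eqref{ineq} with $L_k=\Delta$. Such maps are locally Lipschitz by \cite[Theorem 8.3]{CTV1}, so $v$ satisfies \eqref{energy}. Passing to the limit in \eqref{energy} for $v_j$ shows that the local energies converge. Hence the convergence is strong, and \eqref{stat} holds for $v$.

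Near a point outside $\cS(v)$, Lemma \ref{clear} removes from $v_j$ all phases except the one or two present in $v$. The remaining phase, or difference of phases, solves a linear equation and converges in $C^1$. So $\cS(v_j)$ eventually avoids a neighborhood of that point.
\end{proof}

\subsection{Approximate spines}
Fix $m_0\ge2\sup\Theta$, the supremum being over $x\in B_3$, $r\le1$ and $u\in\cF(\Lambda)$. Define the \emph{excess}
\[
e(x,r)=\inf_q\|d(u_{x,r},q)\|_{B_1}\le1,
\]
where $q$ ranges over cylinders of order at most $m_0$ whose spine meets $\overline{B_1}$.

\begin{lemma}\label{split}
Given $\varepsilon,\rho>0$ there is $\delta>0$ such that the following hold for $u\in\cF(\Lambda)$, $x\in\cS\cap B_2$ and $r\le\delta$.
\begin{enumerate}[(a)]
\item If $e(x,r)\ge\varepsilon$, then for every $\omega$ the set
\[
\{x'\in B_r(x):\ \Theta(x',\delta r)\ge\omega-\delta,\ \Theta(x',16r)\le\omega\}
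\]
lies within $\rho r$ of an affine $(n-3)$-plane.
\item If $\Theta(x,r)\le\gamma(x)+\delta$, then $|e(x,r)-e(x,r/2)|\le\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\delta\to0$, and let $v$ be their limit from Lemma \ref{compact}. In (b), $v$ is homogeneous in $B_1$. So $u_{x,r}$ and $u_{x,r/2}$ have the same limit, a contradiction.

In (a) we obtain affinely independent points $\xi_0,\dots,\xi_{n-2}\in B_2$ such that $(\xi-\xi_i)\cdot\nabla v=\omega v$ in $B_{10}$ for each $i$. Subtracting these identities shows that, in $B_8(\xi_0)$, $v$ is a homogeneous map of two variables. Since $0\in\cS(v)$, we have $\omega>0$. The sectors where $v\ne0$ have opening $\pi/\omega$, and their union is dense. By \eqref{ineq}, adjacent sectors carry different phases and have equal amplitudes. As $0$ is singular, $v$ is a cylinder of order $2\omega$ with spine through $0$. This contradicts $e\ge\varepsilon$.
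\end{proof}

\section{Linearization at cylinders}\label{sec:lin}

Let $p$ be a cylinder of order $m\le m_0$ with spine $\{z=0\}$. Its \emph{signed lift} is $\tilde p=a\re z^{m/2}$, defined on the double cover of $\{z\ne0\}$.

\subsection{Comparison estimate}
\begin{definition}
A \emph{template} is a map $P=p\circ\Phi^{-1}$, where $\Phi\in C^1(B_4,\R^n)$ is $W^{2,\infty}_{loc}$ in $\{z\ne0\}$ and $|\Phi-\mathrm{id}|+|D\Phi-I|\le1/10$. Its \emph{spine} is $\Phi(\{z=0\})$. Its \emph{defect} is the least $\eta$ such that, for every $k$,
\[
|L_kP_k|\le\eta\dist(\cdot,\text{spine})^{m/2-2}\quad\text{a.e.\ in }B_1\cap\{P_k>0\}.
\]
\end{definition}

For example, a cylinder of bounded amplitude has defect at most $C\kappa$.

\begin{lemma}\label{comp}
Let each of $U,P$ be either a $C\kappa_0$-solution in $B_1$ or a template of defect at most $\eta$, for the same operators $L_k$. Then for $t<1$,
\[
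\sup_{B_t}d(U,P)\le C(t)\big(\|d(U,P)\|_{B_1}+\eta\big).
\]
\end{lemma}

\begin{proof}
Let $f=d(U,P)$ and $\hat P_k=P_k-\sum_{j\ne k}P_j$. Let $G$ be the sum of $\dist(\cdot,\text{spine})^{-1/2}$ over the templates among $U,P$. Away from their spines,
\[
\dv(A\nabla\hat P_k)\le-V_kP_k+\sum_{j\ne k}V_jP_j+C\eta G.
\]
For a solution this is \eqref{ineq}. For a template, $\hat P_k$ is $W^{2,\infty}$ across the walls of phase $k$. Across the other walls it has the form $-|h|$ with $h\in W^{2,\infty}$, and Kato's inequality applies.

In the open set $\{U_k>P_k\}$ we have $f=U_k-\hat P_k$ and $|L_kU_k|\le C\eta G$. Therefore
\begin{equation}\label{sub}
\dv(A\nabla f)\ge-Cf-C\eta G
\end{equation}
there, away from the spines. These sets and the sets $\{P_k>U_k\}$ cover $\{f>0\}$. The spines have zero capacity and $f\ge0$, so \eqref{sub} holds in $B_1$.

A spine is a Lipschitz graph $z=h(y)$, and $|z-h|^{-1/2}$ is the divergence of the bounded field $\frac23|z-h|^{-1/2}(0,z-h)$. The claim now follows from the local sup bound for subsolutions \cite[Theorem 8.17]{GT}.
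\end{proof}

\subsection{The linearized problem}
We say that a sequence \emph{tends to $p$} in either of two cases. In the first, it consists of affine rescalings of maps in $\cF(\Lambda)$, at scales tending to $0$, that converge to $p$ in $L^2(B_1)$. In the second, it consists of templates with $\Phi_j\to\mathrm{id}$ in $C^1$.

In both cases, near a point off the spine, only the one or two phases of $p$ are eventually present. For solutions this follows from Lemma \ref{clear}. Giving each of these phases the sign of its sector in $\tilde p$ defines signed lifts of the terms of the sequence.

\begin{lemma}\label{linear}
Let $U_j,P_j$ tend to $p$, for common operators with $\kappa_j\to0$. Suppose that $\|d(U_j,P_j)\|_{B_1}\le E_j\to0$ and that the templates among them have defect $o(E_j)$. Then a subsequence of $(\tilde U_j-\tilde P_j)/E_j$ converges, locally uniformly on the double cover of $B_1\setminus\{z=0\}$, to a harmonic function $w$. For $t<1$, $w$ is bounded in $B_t$ and $d(U_j,P_j)/E_j\to|w|$ in $L^2(B_t)$.
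\end{lemma}

\begin{proof}
By Lemma \ref{comp}, $d(U_j,P_j)/E_j$ is bounded in $B_t$. On compact sets off the spine it equals $|\tilde U_j-\tilde P_j|/E_j$. Near a wall between phases $k$ and $l$, both lifts solve
\[
\dv(A_j\nabla h)+V_kh^+-V_lh^-=o(E_j).
\]
The nonlinearity has Lipschitz constant at most $\kappa_j$. Elliptic estimates and bounded convergence finish the proof.
\end{proof}

The limit $w$ is multiplied by $(-1)^m$ after one turn around the spine. Write its angular Fourier coefficient of order $\nu\in m/2+\mathbf Z$, $\nu\ge0$, as $|z|^\nu h_\nu$. Regard $h_\nu$ as a function on $\R^{n-2}\times\R^{2+2\nu}$ that is radial in the second variable. It is harmonic off the axis and is $O(|z|^{-\nu})$, so the axis is removable.

Hence, in every ball $B_t(\xi)\Subset B_1$ centered on the spine, $w$ has an orthogonal expansion $\sum_{k\ge-m/2}w_k(\cdot-\xi)$ with $w_k\in\cW_k$. Here $k\in\mathbf Z$, and $\cW_k$ is the finite-dimensional space of harmonic functions
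\begin{equation}\label{modes}
\sum_\nu\re\big(z^\nu h_\nu(y,|z|^2)\big),\qquad h_\nu\text{ polynomials},\quad h_0\text{ real},
\end{equation}
that are homogeneous of degree $m/2+k$.

The cylinders near $p$ are parametrized by amplitude, rotation about the spine, tilt and normal translation. The derivative at $p$ of the signed lift with respect to these parameters is an isomorphism onto
\[
\cT=\Big\{\re\Big(c\,z^{m/2}+\Big(c_0+\sum_ic_iy_i\Big)z^{m/2-1}\Big):\ c,c_0,c_i\in\mathbf C\Big\}\subset\cW_{-1}\oplus\cW_0 .
\]
This space is invariant under translations along the spine, and it is the sum of its homogeneous parts. Let $B$ be a ball centered on the spine. For cylinders $q,q'$ near $p$ we conclude that
\begin{equation}\label{param}
\|d(q,q')\|_B\ \asymp\ \sup_Bd(q,q')\ \asymp\ \text{the distance between their parameters}.
\end{equation}

\subsection{Ratio of excesses}
For $\alpha\in(0,1)$ put
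\[
E(x,r)=\big(e(x,r)^2+r^{2\alpha}\big)^{1/2},\qquad R(x,r)=\frac{E(x,r/2)}{E(x,r)}.
\]
Let $u^j\in\cF(\Lambda)$ and $x_j\in\cS(u^j)\cap B_2$, and suppose that $E_j=E(x_j,r_j)\to0$. After passing to a subsequence, the maps $v_j=(u^j)_{x_j,r_j}$ and their optimal cylinders $q_j$ tend to a cylinder $p$. By Lemma \ref{compact}, its spine passes through $0$. The defect of $q_j$ is $O(r_j)=o(E_j)$. Let $w$ be given by Lemma \ref{linear}, and let $b=\lim r_j^\alpha/E_j$. Then $\|w\|_{B_1}^2+b^2\le1$.

\begin{proposition}\label{limit}
Let $x_j'=x_j+r_jT_{x_j}\xi_j\in\cS(u^j)$ with $\xi_j\to\xi$, and let $0<s<1-|\xi|$. Then $\xi$ lies on the spine and $E(x_j',sr_j)/E_j\to g_\xi(s)$, where
\[
g_\xi(s)^2=\sum_kc_k(\xi)s^{2k}+b^2s^{2\alpha}.
\]
Here $c_k(\xi)$ is the squared $L^2(B_1)$ distance from $\cT\cap\cW_k$ to the term $w_k$ of the expansion at $\xi$. Moreover $g_0(1)\le1$.
\end{proposition}

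\begin{proof}
The first claim follows from Lemma \ref{compact}. We have $T_{x_j}^{-1}T_{x_j'}=I+O(r_j)$, so the change of normalization moves cylinders by $o(E_j)$ and can be ignored.

For $\psi\in\cT$ there are cylinders $q_j'$ with $(\tilde q_j'-\tilde q_j)/E_j\to\psi$. For these, $\|d(v_j,q_j')\|_{B_s(\xi_j)}/E_j\to\|w-\psi\|_{B_s(\xi)}$. Conversely, the optimal cylinders for $B_s(\xi_j)$ are within $O(E_j)$ of $q_j$. By \eqref{param} they are of this form along a subsequence. Hence $e(x_j',sr_j)/E_j$ tends to $\inf_{\psi\in\cT}\|w-\psi\|_{B_s(\xi)}/\|p\|_{B_s(\xi)}$. The formula follows by orthogonality.
\end{proof}

\begin{lemma}\label{persist}
Let $\theta=2^{-\sigma}$ with $\sigma\notin\mathbf Z\cup\{\alpha\}$. There is $\varepsilon(\theta,\alpha)>0$ such that, for $x\in\cS\cap B_2$ with $E(x,r)\le\varepsilon$,
\[
R(x,r)\ge\theta\quad\Longrightarrow\quad R(x,r/2)\ge\theta.
\]
\end{lemma}

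\begin{proof}
Otherwise we obtain $g=g_0$ with $g(1)\le1$, $g(\frac12)\ge\theta$ and $g(\frac14)\le\theta g(\frac12)$. By Cauchy--Schwarz,
\begin{equation}\label{three}
\theta g(\tfrac12)\le g(\tfrac12)^2\le g(1)g(\tfrac14)\le\theta g(\tfrac12).
\end{equation}
Equality forces $g(s)=s^\sigma$, but the exponent $\sigma$ does not occur in $g$.
\end{proof}

\begin{lemma}\label{neutral}
Let $\alpha=1/2$ and $\rho>0$. There are $\tau\in(0,1/4)$ and $\varepsilon_1,s_0>0$ with the following property. Suppose that $x\in\cS\cap B_2$, $E(x,r)\le\varepsilon_1$, and $R(x,r),R(x,r/2)\in[1-\tau,1+\tau]$. Then there is an affine $(n-3)$-plane such that each $x'\in\cS\cap B_{r/2}(x)$ at distance at least $\rho r$ from it satisfies $R(x',sr)\ge3/2$ for some dyadic $s\in[s_0,1/4]$.
\end{lemma}

\begin{proof}
Take counterexamples with $\tau,\varepsilon_1,s_0\to0$. Then \eqref{three} holds with $\theta=1$, so $g_0\equiv1$. Thus $b=0$, and $w$ agrees modulo $\cT$ with some $w_0\in\cW_0\setminus\cT$.

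Let $Y=\{\xi\in\R^{n-2}:\partial_\xi w_0\in\cT\}$. Suppose that $Y=\R^{n-2}$. Then $\sum y_i\partial_{y_i}w_0$ lies in $\cT$. The function $w_0-\sum y_i\partial_{y_i}w_0\in\cW_0$ is independent of $y$, so it lies in $\cT$ too. This contradicts $w_0\notin\cT$. Hence $\dim Y\le n-3$.

Choose an $(n-3)$-plane containing $x_j+T_{x_j}Y$. The points $x_j'$ violating the conclusion for this plane give a limit $\xi\notin Y$. The $\cW_{-1}$ term of $w_0$ at $\xi$ is $\partial_\xi w_0$, so $c_{-1}(\xi)>0$. Hence $g_\xi(s/2)>\frac32g_\xi(s)$ for some dyadic $s\le1/4$. By Proposition \ref{limit}, $R(x_j',sr_j)>3/2$ for large $j$, a contradiction.
\end{proof}

\section{Size estimate}\label{sec:size}

\subsection{Minkowski-type estimate}
\begin{theorem}\label{size}
Let $u\in\cF(\Lambda)$ and $0<r\le s\le2$. Every subset of $\cS\cap B_1$ of diameter at most $s$ can be covered by $C(n,\Lambda)(s/r)^{n-2}$ balls of radius $r$.
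\end{theorem}

In this section $\alpha=1/2$ and all scales are dyadic.

\subsection{Packing bound}
Let $x\in\cS\cap B_1$, and suppose that $E(x,t)$ is small. Let $\Pi(x,t)$ be the image under $T_x$ of the linear subspace parallel to the spine of an optimal cylinder. By Lemma \ref{compact},
\begin{equation}\label{tube}
\dist(x'-x,\Pi(x,t))\le t/1000\quad\text{for }x'\in\cS\cap B_{t/2}(x).
\end{equation}
By \eqref{param}, the angle between $\Pi(x,t)$ and $\Pi(x,t/2)$ is at most $C(E(x,t)+E(x,t/2))$.

\begin{lemma}\label{pack}
There are $\varepsilon_0>0$ and $C_0=C_0(n)$ with the following property. Let $F\subset\cS\cap B_1$ have diameter at most $s$. For $x\in F$, let $s_x\in[r,s]$ satisfy $\sum_{s_x<t\le s}E(x,t)\le\varepsilon_0$. Then there is $F'\subset F$ such that the balls $B_{s_x/8}(x)$, $x\in F'$, cover $F$ and $\sum_{x\in F'}s_x^{n-2}\le C_0s^{n-2}$.
\end{lemma}

\begin{proof}
By Vitali's lemma we can cover $F$ so that the balls $B_{s_x/40}(x)$, $x\in F'$, are disjoint. At most $C(n)$ of them have $s_x=s$. Split the other points of $F'$ into $C(n)$ groups of diameter at most $s/200$, in each of which the planes $\Pi(x,s)$ are within $1/100$ of a common plane $\Pi$.

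Let $x\ne x'$ be in one group and $h=|x-x'|$. Choose $t\in(40h,80h]$, so that $s_x<t\le s$. If $\varepsilon_0$ is small, $\Pi(x,t)$ is within $1/50$ of $\Pi$. By \eqref{tube}, the projections of $x$ and $x'$ to $\Pi$ are at least $h/2$ apart. So the balls in $\Pi$ of radii $s_x/80$ about the projected points are disjoint. They lie in a ball of radius $s$, which proves the bound.
\end{proof}

\subsection{Inductive covering}
\begin{proof}[Proof of Theorem \ref{size}]
We choose constants in the following order.
\begin{itemize}
\item A small $\rho_1$, and then $\tau,\varepsilon_1,s_0$ from Lemma \ref{neutral} for $\rho_1$.
\item A number $\varepsilon\le\min\{\varepsilon_1,\tau\varepsilon_0/4\}$ for which Lemma \ref{persist} applies with $\theta=1\pm\tau$.
\item A small $\rho_2$, and then $\delta$ from Lemma \ref{split} for $\varepsilon/2$ and $\rho_2$.
\item A scale $s_*\le\min\{\delta,\varepsilon^2/4,1/16\}$.
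\end{itemize}
It suffices to treat $s\le s_*$.

Fix $r$. Let $\cN(F)$ be $r^{n-2}$ times the least number of $r$-balls covering $F$. Let $M(\omega)$ be the supremum of $\cN(F)/s^{n-2}$ over all $s\in[r,s_*]$ and all $F\subset\cS\cap B_1$ of diameter at most $s$ on which $\Theta(\cdot,16s)\le\omega$. Define $M^+(\omega)$ in the same way, with the extra condition $R(\cdot,s)\ge1+\tau$ on $F$. Both numbers are finite. We must bound $M$ independently of $r$.

\emph{Stopping scales.} Take $F$ and $s$ as in the definition of $M(\omega)$. Call $(x,t)$ \emph{far} if $E(x,t)>\varepsilon$. Call it \emph{neutral} if it is not far and $R(x,t),R(x,t/2)\in[1-\tau,1+\tau)$. For $x\in F$, let $s_x$ be the largest $t\in[r,s]$ such that $(x,t)$ is far or neutral, or $t=r$.

Let $t$ decrease through $(s_x,s]$. By Lemma \ref{persist}, we first have $R<1-\tau$, then $R\in[1-\tau,1+\tau)$, and then $R\ge1+\tau$. Any of these blocks may be empty. The middle block has at most one scale, since no scale in $(s_x,s]$ is neutral. Summing two geometric series gives
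\[
\sum_{s_x<t\le s}E(x,t)\le4\varepsilon/\tau\le\varepsilon_0 .
\]
So Lemma \ref{pack} applies, and it remains to estimate $\cN(F_x)$ for $F_x=F\cap B_{s_x/8}(x)$. If $s_x=r$, then $\cN(F_x)\le s_x^{n-2}$. In the other cases we split $F_x$ into a bounded number of pieces. A piece whose scale is below $r$ contributes at most $s_x^{n-2}$.

\emph{Far balls.} By Lemma \ref{split}(a), the points of $F_x$ with $\Theta(\cdot,\delta s_x)\ge\omega-\delta$ split into $C_1(n)\rho_2^{3-n}$ pieces of diameter at most $\rho_2s_x$. Split the other points into pieces of diameter at most $\delta s_x/16$. We get
\[
\cN(F_x)\le\big(C_1\rho_2M(\omega)+CM(\omega-\delta)+C\big)s_x^{n-2}.
\]

\emph{Neutral balls.} In the same way, Lemma \ref{neutral} gives
\[
\cN(F_x)\le\big(C_1\rho_1M(\omega)+C_2M^+(\omega)+C\big)s_x^{n-2},
\]
where $C_2$ depends only on $n$ and $s_0$.

\emph{Conclusion.} If $R(\cdot,s)\ge1+\tau$ on $F$, then by Lemma \ref{persist} no stopping scale is neutral. Therefore
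\begin{align*}
M^+(\omega)&\le C_0\big(C_1\rho_2M(\omega)+CM(\omega-\delta)+C\big),\\
M(\omega)&\le C_0\big(C_1(\rho_1+\rho_2)M(\omega)+C_2M^+(\omega)+CM(\omega-\delta)+C\big).
\end{align*}
Choose $\rho_1$ with $C_0C_1\rho_1\le1/4$, and $\rho_2$ with $C_0C_1\rho_2(1+C_0C_2)\le1/4$. Then $M(\omega)\le CM(\omega-\delta)+C$. Since $M(-1)=0$ and $\Theta\le C$, a bounded number of iterations finishes the proof.
\end{proof}

\section{Unique blowups and rectifiability}\label{sec:rect}

In this section and the next we fix $u\in\cF(\Lambda)$ and write $\cS$ for $\cS(u)\cap B_1$. Constants may now depend on $u$. The scales in $e$, $E$ and $R$ are dyadic.

\subsection{A dichotomy}
We say that $t$ is \emph{$\delta$-pinched} at $x$ if $t\le\delta$ and $\Theta(x,t)\le\gamma(x)+\delta$. All smaller scales are then $\delta$-pinched too.

\begin{lemma}\label{dich}
Let $\alpha\in(0,1)$ and $x\in\cS$. Either $R(x,t)\to1$ as $t\to0$, or for each $\beta\in(0,\alpha)$ we have $R(x,t)<2^{-\beta}$ at all $\delta(\alpha,\beta)$-pinched scales.
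\end{lemma}

\begin{proof}
Let $\theta\in(2^{-\alpha},2)\setminus\{1\}$, and take $\varepsilon$ from Lemma \ref{persist}. Suppose that $\delta$ is small, $t$ is $\delta$-pinched and $E(x,t)>\varepsilon$. Then by Lemma \ref{split}(b), both $R(x,t)$ and $R(x,t/2)$ are closer to $1$ than $\theta$ is. So at pinched scales the implication of Lemma \ref{persist} holds with no smallness assumption on $E$. As $E$ is bounded, taking $\theta>1$ gives $\limsup R\le1$.

Suppose that $R\not\to1$. Then for some $\theta<1$ we have $R<\theta$ at arbitrarily small scales, and hence at all small scales. In particular $E\to0$. If $R\ge2^{-\beta}$ at one pinched scale, then $R\in[2^{-\beta},\theta]$ at all small scales. Proposition \ref{limit} then gives $g_0\not\equiv0$ with $g_0(s/2)/g_0(s)\in[2^{-\beta},\theta]$ for all small dyadic $s$. This is impossible, because the ratio tends to $2^{-\sigma}$ for some $\sigma\in\mathbf Z\cup\{\alpha\}$.
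\end{proof}

Let $\Gamma$ be the set where the second alternative holds. It consists of the points where $e(x,t)=O(t^\beta)$ for some $\beta>0$, so it does not depend on $\alpha$.

\begin{proposition}\label{except}
The set $\cS\setminus\Gamma$ has dimension at most $n-3$, and is countable if $n=3$.
\end{proposition}

\begin{proof}
Let $\alpha=1/2$ and fix a dyadic $\rho\le1/16$. Take $\tau,\varepsilon_1$ from Lemma \ref{neutral}, and $\delta$ from Lemma \ref{split} for $\varepsilon_1/2$ and $\rho$. Then $\cS\setminus\Gamma$ is a countable union of sets $F$ with the following property. For some $\omega$ and some small $t_0$,
\[
|R(x,t)-1|\le\tau\quad\text{and}\quad\omega-\delta\le\Theta(x,16t)\le\omega\qquad(x\in F,\ t\le t_0).
\]
For such $x$ and $t$, the set $F\cap B_{t/2}(x)$ lies within $\rho t$ of an $(n-3)$-plane. If $E(x,t)>\varepsilon_1$ this is Lemma \ref{split}(a), and otherwise it is Lemma \ref{neutral}.

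So $F\cap B_{t/2}(x)$ is covered by $C(n)\rho^{3-n}$ balls of radius $\rho t/2$ centered in $F$. Iterating gives $\dim F\le n-3+\log C(n)/\log(1/\rho)$, and we let $\rho\to0$. If $n=3$, then $F\cap B_{t/2}(x)$ has diameter at most $t/8$ for all small $t$. Hence $F$ is discrete.
\end{proof}

\subsection{First order structure}
Put $\Gamma_m=\{x\in\Gamma:\gamma(x)=m/2\}$.

\begin{proposition}\label{first}
We have $\Gamma=\bigcup_{m=3}^{m_0}\Gamma_m$, and each $\Gamma_m$ is locally compact. For $x\in\Gamma_m$ there is a map $Q_x$ such that $Q_x\circ T_x$ is a cylinder of order $m$ with spine through $0$, and
\begin{equation}\label{rate}
d\big(u(x+h),Q_x(h)\big)\le C_\beta|h|^{m/2+\beta}\quad\text{for every }\beta<1,
\end{equation}
uniformly on compact subsets of $\Gamma_m$. The map $x\mapsto Q_x$ is continuous, and $\Gamma_m$ is locally contained in a $C^{1,\beta}$ manifold of dimension $n-2$.
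\end{proposition}

\begin{proof}
Lemma \ref{dich} with $\alpha>\beta$ gives $e(x,t)\le Ct^\beta$. Regard the optimal cylinder at scale $t$ as an approximation of $u^x$ in $B_t$, and compare it with the one at scale $t/2$. By \eqref{param}, they have the same order $m$, their amplitudes have ratio $1+O(t^\beta)$, and they differ by a rotation of size $O(t^\beta)$ and a translation of size $O(t^{1+\beta})$. Summing over scales gives a limit cylinder with spine through $0$, and \eqref{rate} in the $L^2$ sense. Lemma \ref{comp} gives the pointwise bound. By Lemma \ref{compact}, $\gamma(x)=m/2$.

The function $\Theta(\cdot,t)$ is continuous, and $\gamma$ is constant on $\Gamma_m$. So near a given point of $\Gamma_m$, one scale is pinched at all points of $\Gamma_m$. Hence \eqref{rate} is locally uniform, with amplitudes bounded above and below. It therefore passes to limit points, and $\Gamma_m$ is locally compact.

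Let $\Pi_x$ be the spine of $Q_x$. Compare \eqref{rate} at $x$ and $x'$ in a ball of radius $4|x-x'|$. By \eqref{param}, $Q_x$ and $\Pi_x$ are $\beta$-H\"older in $x$, and $\dist(x'-x,\Pi_x)\le C|x-x'|^{1+\beta}$. Whitney's extension theorem gives the manifold, with tangent plane $\Pi_x$ at each $x\in\Gamma_m$.
\end{proof}

\subsection{Minkowski content}
\begin{proposition}\label{content}
The measures $\nu_r=(\pi r^2)^{-1}\cL^n\llcorner B_r(\cS)$ converge weakly in $B_1$ to $\cH^{n-2}\llcorner\cS$.
\end{proposition}

\begin{proof}
By Theorem \ref{size}, a subsequential limit $\nu$ satisfies $\nu(B_s(x))\le Cs^{n-2}$. So $\nu=f\,\cH^{n-2}\llcorner\cS$ for some $f$. The Minkowski content of a compact subset of a $C^1$ manifold equals its measure \cite[3.2.39]{Fe}, so $f\ge1$.

Almost every $x_0\in\cS$ lies in some $\Gamma_m$ and is a density point of $\Gamma_m$ in the manifold $\mathcal M$ of Proposition \ref{first}. Fix $\eta\in(0,1)$. For $x\in\cS\cap B_{2s}(x_0)$ let $d_x=\dist(x,\Gamma_m)$. The $r$-neighborhood of the points with $d_x\le\eta r$ lies in $B_{(1+\eta)r}(\mathcal M)$.

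For the other points, apply \eqref{tube} at a nearest point of $\Gamma_m$. For small $s$ this gives $\dist(x,\mathcal M)\le d_x/20$. So $B_{d_x/5}(x)$ contains a part of $\mathcal M\setminus\Gamma_m$ of measure at least $cd_x^{n-2}$. By Vitali's lemma these points are covered by balls of radii $d_i\ge\eta r$, with $\sum d_i^{n-2}=o(s^{n-2})$ uniformly in $r$. By Theorem \ref{size} they contribute at most $C\eta^{2-n}\sum d_i^{n-2}$ to $\nu_r$. Letting $r\to0$ and then $s\to0$ gives $f\le(1+\eta)^2$ almost everywhere.
\end{proof}

\section{Smoothness}\label{sec:smooth}

We now assume that $A$ and the $V_k$ are smooth, and fix $m$. At $x\in\Gamma_m$ we use \emph{adapted} affine coordinates $X=(y,z)$ centered at $x$. In these, $A(0)=I$ and $Q_x=p$ with $\tilde p=\re z^{m/2}$. All bounds in this section are uniform for $x$ in compact subsets of $\Gamma_m$. To \emph{rescale by $t$} means to replace a map $P$ by $t^{-m/2}P(t\,\cdot)$.

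\subsection{Approximate solutions}
The potential jumps across the walls, so polynomials do not suffice. Write $z=\varrho e^{\mathrm i\vartheta}$. A \emph{monomial of degree $k$} is a complex function
\[
y^\mu\varrho^{\,i}(\log\varrho)^lf(\vartheta),\qquad|\mu|+i=k,
\]
with integers $i,l\ge0$ and $f$ of period $2\pi$. We use two spaces of such functions.
\begin{itemize}
\item $\cB_k$ is spanned by the $y^\mu$ of degree $k$, and by the monomials of degree $k$ with $i\ge1$ and $f\in L^\infty$.
\item $\cA_k$ is spanned by the $y^\mu$, $y^\mu z$, $y^\mu\bar z$ of degree $k$, and by the monomials of degree $k$ with $i\ge2$ and $f\in W^{2,\infty}$.
\end{itemize}

Let $\zeta=\zeta_1+\dots+\zeta_K$ with $\zeta_k\in\cA_{k+1}$. Then $\Phi(y,z)=(y,z+\zeta)$ is a $C^1$ diffeomorphism near $0$, with $D\Phi(0)=I$. Put $P[\zeta]=p\circ\Phi^{-1}$. Its spine is the polynomial graph $z=\zeta(y,0)$, and the second derivatives of its signed lift are $O(\dist(\cdot,\text{spine})^{m/2-2})$. Pulled back by $\Phi$, the error in its equation is
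\[
\mathcal E=\dv(A_\Phi\nabla\tilde p)+(\det D\Phi)(V\circ\Phi)\tilde p,\qquad A_\Phi=(\det D\Phi)\,D\Phi^{-1}(A\circ\Phi)D\Phi^{-T}.
\]
Here $V=V_k$ on the sectors of phase $k$.

By Taylor's formula, $A_\Phi-I$ has an expansion in elements of $\cB_k$, $k\ge1$, with Lipschitz angular factors. Its terms with $i=0$ do not depend on $z$. The remainder after degree $K$ is $O(|X|^{K+\beta})$, with gradient $O(|X|^{K+\beta}/\varrho)$. It follows that, for every $\beta<1$,
\begin{equation}\label{resid}
\mathcal E=\sum_{k=1}^K\re(z^{m/2-2}b_k)+O\big(|X|^{K+\beta}\varrho^{m/2-2}\big),\qquad b_k\in\cB_k.
\end{equation}
The $k$-th term depends only on $\zeta_1,\dots,\zeta_k$, and $\zeta_k$ enters it only through $-\frac m2\Delta\re(z^{m/2-1}\zeta_k)$. On balls where $D\zeta$ is small, the constant in the remainder is polynomial in the size of the coefficients of $\zeta$.

We call $\zeta$ a \emph{model of order $K$} if the sum in \eqref{resid} vanishes. Then $P[\zeta]$, rescaled by a small $t$, is a template of defect $O(t^{K+\beta})$.

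For $K\ge1$, let $\cT_K\subset\cW_K$ consist of the functions \eqref{modes} that contain only orders $\nu\ge m/2-1$. For $\psi\in\cT_K$ put
\[
\chi_\psi=-\frac2m\sum_\nu z^{\nu-m/2+1}h_\nu\in\cA_{K+1},\quad\text{so that}\quad\psi=-\frac m2\re(z^{m/2-1}\chi_\psi).
\]

\begin{lemma}\label{model}
If $\zeta$ is a model of order $K-1$, there is $\zeta_K\in\cA_{K+1}$ such that $\zeta+\zeta_K+\chi_\psi$ is a model of order $K$ for every $\psi\in\cT_K$. The function $\zeta_K$ is bounded in terms of $\zeta$ and the coefficients.
\end{lemma}

\begin{proof}
Since $\psi$ is harmonic, it suffices to solve $\Delta(z^{m/2-1}\chi)=z^{m/2-2}b$ with $\chi\in\cA_{K+1}$, for each monomial $b\in\cB_K$. We first solve it with $\Delta_z$ in place of $\Delta$.

If $b=y^\mu$, take $\chi=y^\mu\bar z/(2m-4)$. If $i\ge1$, let $\sigma=m/2+i$ and use
\[
\Delta_z\big(\varrho^\sigma\log^l\!\varrho\,f\big)=\varrho^{\sigma-2}\big[(f''+\sigma^2f)\log^l\!\varrho+2l\sigma f\log^{l-1}\!\varrho+l(l-1)f\log^{l-2}\!\varrho\big].
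\]
The operator $f''+\sigma^2f$ is invertible on the complement of $e^{\pm\mathrm i\sigma\vartheta}$, and these two modes are obtained by raising $l$ by one. Induction on $l$ gives a solution $\chi$ with radial power $i+1\ge2$ and angular factors in $W^{2,\infty}$.

In both cases the leftover term $\Delta_y(z^{m/2-1}\chi)$ lies in $z^{m/2-2}\cB_K$ and has lower degree in $y$. Induction on $|\mu|$ finishes the proof.
\end{proof}

\subsection{Junctions that do not split}
\begin{lemma}\label{nosplit}
In Lemma \ref{linear}, let the $P_j$ be rescaled models, with $A_j\to I$ and $V_{k,j}\to0$ smoothly. Let $\xi_j\to\xi\in B_{3/4}$ satisfy
\begin{equation}\label{unif}
\sup_{0<|h|\le1/8}|h|^{-m/2}\,d\big(U_j(\xi_j+h),p(h)\big)\to0.
\end{equation}
Then $\xi_j$ is within $O(E_j)$ of the spine of $P_j$. In the expansion of $w$ at $\xi$, the terms of degree less than $m/2$ belong to $\cT$.
\end{lemma}

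\begin{proof}
By \eqref{unif}, $\xi$ lies on the spine of $p$. Choose vectors $a_j\to0$ in the $z$-plane such that the spine of $P_j'=P_j(\cdot+a_j)$ contains $\xi_j$. Put $E_j'=E_j+|a_j|$. Then $P_j'$ has defect $o(E_j')$, and $\|d(U_j,P_j')\|_{B_1}\le CE_j'$. For dyadic $s\le1/8$ define
\[
G_j(s)^2=s^{-n-m}\|d(U_j,P_j')\|^2_{B_s(\xi_j)}+(E_j')^2.
\]
By \eqref{unif} and $D\Phi_j\to I$, we have $\sup_sG_j(s)\to0$.

We claim that, for large $j$ and all $s$, the inequality $G_j(s/2)\ge\frac32G_j(s)$ implies $G_j(s/4)\ge\frac32G_j(s/2)$. If this fails at scales $s_j$, rescale by $s_j$ about $\xi_j$. Both sequences still tend to $p$, and the defects do not increase. By Lemma \ref{linear}, $G_j(ss_j)^2/G_j(s_j)^2$ converges to a series $\sum_{k\in\mathbf Z}c_ks^{2k}$ with $c_k\ge0$ and $\sum c_k\le1$. Now \eqref{three} with $\theta=3/2$ gives a contradiction.

Since $G_j$ is bounded, the claim shows that $G_j(s/2)<\frac32G_j(s)$ for all $s$. Hence $G_j(s)\le CE_j's^{-\log_2(3/2)}$. As $\log_2(3/2)<1$, the limit $w'$ of $(\tilde U_j-\tilde P_j')/E_j'$ has no terms of degree less than $m/2$ at $\xi$.

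On the other hand $w'=cw-a\cdot\nabla\tilde p$, where $c=\lim E_j/E_j'$, $a=\lim a_j/E_j'$ and $c+|a|=1$. If $c=0$, then $w'$ is nonzero and homogeneous of degree $m/2-1$, which is impossible. So $c>0$ along every subsequence, and both assertions follow.
\end{proof}

\subsection{Expansions of every order}
\begin{proposition}\label{higher}
There are sets $\Gamma_m=\Gamma^0\supset\Gamma^1\supset\cdots$ such that each $\Gamma^{K-1}\setminus\Gamma^K$ has dimension at most $n-3$, and is countable if $n=3$. At each $x\in\Gamma^K$ there is a model $\zeta^K_x$ of order $K$, with bounded coefficients, such that for small $t$,
\begin{equation}\label{rateK}
\sup_{B_t}d\big(u,P[\zeta_x^K]\big)\le C_\beta t^{m/2+K+\beta}\quad\text{for every }\beta<1.
\end{equation}
Moreover $\zeta_x^K-\zeta_x^{K-1}\in\cA_{K+1}$.
\end{proposition}

\begin{proof}
For $K=0$ this is \eqref{rate}, with $\zeta^0_x=0$. Let $K\ge1$ and $x\in\Gamma^{K-1}$.

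\emph{Step 1: the excess of order $K$.} Put $P^\psi=P[\zeta_x^{K-1}+\zeta_K+\chi_\psi]$, as in Lemma \ref{model}. We restrict to $|\psi|t^K\le\varepsilon$, with $\varepsilon$ small and fixed. After rescaling by $t$, the derivative of $\tilde P^\psi$ in $\psi$ is bounded. Away from the spine it is close to $t^K$ times the identity of $\cT_K$. So for small $t$,
\begin{equation}\label{paramK}
t^{-(n+m)/2}\|d(P^\psi,P^{\psi'})\|_{B_t}\asymp|\psi-\psi'|\,t^K.
\end{equation}
Let $e_K(t)$ be the minimum of $t^{-(n+m)/2}\|d(u,P^\psi)\|_{B_t}$, attained at $\psi_t$. For $\alpha\in(0,1)$ put
\[
E_K(t)^2=e_K(t)^2+t^{2(K+\alpha)},\qquad R_K(t)=E_K(t/2)/E_K(t).
\]
The induction hypothesis and \eqref{paramK} give $e_K(t)\le Ct^{K-1+\beta}$ and $|\psi_t|\le Ct^{\beta-1}$ for every $\beta<1$. The remainder in \eqref{resid} is polynomial in $|\psi|$. Hence $P^{\psi_t}$, rescaled by $t$, has defect $O(t^{K+\beta})$ for every $\beta<1$. This is $o(E_K(t))$.

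Lemma \ref{linear} thus applies along any $t_j\to0$, with $x_j\in\Gamma^{K-1}$ in a compact subset of $\Gamma_m$. Repeat the proof of Proposition \ref{limit}, using \eqref{paramK} in place of \eqref{param}. For $s<1$ we get
\[
\frac{E_K(st_j)^2}{E_K(t_j)^2}\to g(s)^2=\sum_{k\in\mathbf Z}c_ks^{2k}+b^2s^{2(K+\alpha)},\qquad g(1)\le1.
\]
Here $c_k=\|w_k\|^2_{B_1}$ for $k\ne K$, and $c_K=\dist(w_K,\cT_K)^2$.

\emph{Step 2: the dichotomy.} Let $\sigma\notin\mathbf Z\cup\{K+\alpha\}$. By \eqref{three}, there is a uniform $t_0(\sigma)$ such that if $R_K\ge2^{-\sigma}$ at one scale $t\le t_0$, then this holds at all smaller scales. For $\sigma<K$ that would contradict the bound on $e_K$, so $\limsup R_K\le2^{-K}$. As in Lemma \ref{dich}, one of two cases occurs:
\begin{enumerate}[(A)]
\item $R_K(t)<2^{-\sigma}$ for every $\sigma\in(K,K+\alpha)$ and all $t\le t_0(\sigma)$;
\item $R_K(t)\to2^{-K}$.
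\end{enumerate}
Case (A) holds exactly when $e_K=O(t^\sigma)$ for some $\sigma>K$, so it does not depend on $\alpha$. Let $\Gamma^K$ be the set where it holds.

On $\Gamma^K$ we have $e_K(t)\le Ct^{K+\beta}$ uniformly, for every $\beta<1$. By \eqref{paramK}, $|\psi_t-\psi_{t/2}|\le Ct^\beta$. So $\psi_t$ converges at rate $t^\beta$ to a bounded limit $\psi_0$. Take $\zeta_x^K=\zeta_x^{K-1}+\zeta_K+\chi_{\psi_0}$. Lemma \ref{comp} gives \eqref{rateK}.

\emph{Step 3: the exceptional set.} Let $x\in Z=\Gamma^{K-1}\setminus\Gamma^K$, and let $t_j\to0$ be dyadic. By (B), along a subsequence $g(s)=s^K$. Thus $w\in\cW_K\setminus\cT_K$, and in \eqref{modes} we have $h_\nu\ne0$ for some $\nu\le m/2-2$. Harmonicity determines $h_\nu$ from $h=h_\nu(\cdot,0)$, so $h$ is a nonzero homogeneous polynomial.

Suppose that $t_j\xi_j\in\Gamma_m$ and $\xi_j\to\xi\in\overline{B_{1/2}}$. Then \eqref{unif} holds by Proposition \ref{first}. By Lemma \ref{nosplit}, $\xi=(y,0)$ and the term $\re(z^\nu h(y))$ vanishes. So the sets $t_j^{-1}\Gamma_m\cap B_{1/2}$ accumulate only on $\{z=0,\ h(y)=0\}$, which has dimension at most $n-3$. Consequently, for $\sigma>n-3$,
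\[
t^{-\sigma}\cH^\sigma_\infty\big(Z\cap B_t(x)\big)\to0\quad\text{at every }x\in Z.
\]
But this ratio has positive upper limit at $\cH^\sigma$-almost every point of $Z$ \cite[2.10.19]{Fe}. Hence $\cH^\sigma(Z)=0$. If $n=3$, then $h$ can vanish only at $0$. So $x$ is isolated in $\Gamma_m$, and $Z$ is countable.
\end{proof}

\subsection{The smooth manifold}
\begin{proposition}\label{whitney}
The set $\cS_m=\bigcap_K\Gamma^K$ is locally contained in a $C^\infty$ manifold of dimension $n-2$.
\end{proposition}

\begin{proof}
Fix $x_0\in\cS_m$, and let $\pi$ be the orthogonal projection to $\Pi_{x_0}$. Near $x_0$, the set $\Gamma_m$ is a Lipschitz graph over a subset of $\Pi_{x_0}$. Let $K\ge1$. For $x\in\cS_m$ near $x_0$, the spine of $P[\zeta^K_x]$ is, near $x$, the graph over $\Pi_{x_0}$ of a function $h^K_x$ with uniform $C^{K+1}$ bounds. We claim that for $x,x'\in\cS_m$ with $t=|x-x'|$ small,
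\begin{equation}\label{compat}
|h_x^K-h_{x'}^K|\le Ct^{K+1}\quad\text{in }B_{ct}(\pi x').
\end{equation}

Suppose this fails along $x_j,x_j'$ with $t_j\to0$. In the adapted coordinates at $x_j$, rescale by a fixed multiple of $t_j$ so that $x_j'\in B_{1/4}$. Let $P_j$ and $U_j$ be the rescaled models at $x_j$ and $x_j'$. By the continuity of $Q_x$, both are templates tending to $p$. Their defects are $o(t_j^K)$, and $d(U_j,P_j)=o(t_j^K)$ by \eqref{rateK}. Any points $\xi_j\in B_{1/2}$ on the spines of the $U_j$ satisfy \eqref{unif}. By Lemma \ref{nosplit} with $E_j=t_j^K$, they lie within $O(t_j^K)$ of the spine of $P_j$. Scaling back proves \eqref{compat}.

By \eqref{compat}, the Taylor polynomials of degree $K$ of $h_x^K$ at $\pi x$ and of $h_{x'}^K$ at $\pi x'$ differ by $O(t^{K+1})$ on a ball of radius $ct$. So their derivatives of order $i\le K$ differ by $O(t^{K+1-i})$ there. These polynomials do not change when a model of higher order is used, since $\zeta^{K+1}_x-\zeta^K_x\in\cA_{K+2}$. They therefore define a Whitney field of class $C^\infty$ on the closure of the projected set. Whitney's extension theorem \cite{Wh} gives a smooth function whose graph contains $\cS_m$ near $x_0$.
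\end{proof}

\section{Optimal partitions and maps into trees}\label{sec:final}

Let $u$ be an optimal map. By Theorem \ref{known} and inner variations, it satisfies \eqref{ineq} and \eqref{stat} with $A=I$, $V_k=\lambda_k$ and $\kappa=C\lambda_M$. For the proof of Theorem \ref{main1} we dilate $\Omega$ so that $\lambda_M=1$, keeping $\|u_k\|_\Omega=1$. Each $u_k$, extended by zero, is a subsolution in $\R^n$. Hence $|u|\le C(n)$.

\subsection{Uniform doubling}
\begin{lemma}\label{hole}
Define $R_1$ by $\lambda_1(B_{R_1})=1/2$. If $B_{R_1}(x)\subset\Omega$, then $\int_{B_{2R_1}(x)}|u|^2\ge1/2$.
\end{lemma}

\begin{proof}
Let $\mu_k=\int_{B_{2R_1}(x)}u_k^2$, and suppose that $\sum\mu_k<1/2$. Let $\varphi$ vanish in $B_{R_1}(x)$ and equal $1$ outside $B_{2R_1}(x)$, with $|\nabla\varphi|^2\le R_1^{-2}\le1/2$. The Rayleigh quotient of $\varphi u_k$ is
\[
\lambda_k+\frac{\int|\nabla\varphi|^2u_k^2}{\int\varphi^2u_k^2}\le\lambda_k+\mu_k.
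\]
Replace one phase with $\lambda_k=1$ by the first eigenfunction of $B_{R_1}(x)$, and every other phase by $\varphi u_k$. The sum of the Rayleigh quotients changes by at most $-1/2+\sum\mu_k<0$. This contradicts minimality.
\end{proof}

\begin{lemma}\label{unifdoub}
There are $r_0,c,\Lambda,R_2$ depending only on $n$ such that $\|u\|_{B_{r_0}(x)}\ge c$ and $u(x+r_0\,\cdot)\in\cF(\Lambda)$ whenever $\dist(x,\partial\Omega)\ge R_2$.
\end{lemma}

\begin{proof}
Choose $r_0$ so that the maps $u(x+r_0\,\cdot)$ are $\kappa_0$-solutions. Since $|u|\le C$, a lower bound for $\|u\|_{B_{r_0}(x')}$ places $u(x'+r_0\,\cdot)$ in some $\cF(\Lambda)$. Lemma \ref{freq} then gives a lower bound at all centers within $r_0$ of $x'$. By Lemma \ref{hole}, such a bound holds at some $x'\in B_{2R_1}(x)$. It reaches $x$ in $C(n)$ steps.
\end{proof}

\subsection{Reflection at the boundary}\label{reflect}
Suppose that $\partial\Omega$ is $C^{1,1}$. Before the dilation we had $\lambda_M\ge\lambda_1(\Omega)$, so the dilated domains have $C^{1,1}$ bounds independent of $N$. Comparison with the solution of $-\Delta h=C$ in $H^1_0(\Omega)$ shows that $u$ vanishes continuously on $\partial\Omega$.

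Write $\partial\Omega$ locally as the graph of $f$ over a tangent plane, with inner unit normal $\mathbf n$. For a standard mollifier $\phi_t$ put
\[
\Psi(x',t)=(x',f(x'))+t\,(\phi_t*\mathbf n)(x'),\qquad t\ge0.
\]
This is a $C^{1,1}$ chart, and $\partial_t\Psi=\mathbf n$ at $t=0$. The pulled-back Laplacian therefore has a Lipschitz matrix $A$, with $a^{in}=0$ at $t=0$ for $i<n$. So $A$ remains Lipschitz when it is extended to $t<0$ by reflection. Extend $u\circ\Psi$ by reflection too, assigning $N$ new phases to the mirror images. Call the resulting map $u^*$. It takes values in $\Sigma_{2N}$.

To check \eqref{ineq}, let $\nu_k=L_ku^*_k\ge0$ for $k\le N$, and let $\nu_k^*$ be its mirror image. In $\{t>0\}$ we have $\nu_k\le\sum_{j\ne k}\nu_j$. On $\{t=0\}$ we have $\nu_k=\nu_k^*$, and in $\{t<0\}$ we have $\nu_k=0$. This gives \eqref{ineq} for $k\le N$, and by symmetry for the new phases.

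To check \eqref{stat}, note that its left side is unchanged when $X$ is replaced by its reflection-symmetric part. That part is tangent to $\{t=0\}$, so it generates admissible inner variations of $u$.

Thus, for a suitable $r_0(\Omega)$, each $x\in\overline\Omega$ has a chart of size $r_0$ in which $u$ or $u^*$ is a $\kappa_0$-solution. These maps belong to $\cF(\Lambda)$ with $\Lambda=\Lambda(\Omega)$, by the chain argument of Lemma \ref{unifdoub}. Indeed, if the original $\lambda_M$ is large, each $x\in\overline\Omega$ is joined by a segment of length at most $R_2$ to a point where Lemma \ref{unifdoub} applies. Otherwise the dilated domain has bounded volume and intrinsic diameter, and we start the chain from $\|u\|_\Omega\ge1$.

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main1}]
(a) The Faber--Krahn inequality gives $|\Omega|\ge cN$ in the dilated domain. Integrating Lemma \ref{hole} in $x$ gives $|\{\dist(\cdot,\partial\Omega)>R_1\}|\le CN$. By the first bound the dilation factor tends to infinity with $N$. So for $N\ge N_0(\Omega)$ this set has measure at least $|\Omega|/2$. Scaling back gives (a).

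(b) Cover $B_{R+1}(x)$ by $CR^n$ balls of radius $r_0$. By Lemma \ref{unifdoub} and Theorem \ref{size}, $\cS\cap B_{R+1}(x)$ is covered by $CR^nr^{2-n}$ balls of radius $r$. This proves the upper bounds.

For the lower bounds, let $x'\in\Omega_k$ with $\dist(x',\partial\Omega)\ge R_2$. Lemmas \ref{clear} and \ref{unifdoub} give $\|u_k\|_{B_{r_0}(x')}\ge c$. Since $\|u_k\|_\Omega=1$ and $\Omega_k$ is connected, every cell meeting $B_R(x)$ has diameter at most some $D(n)$, provided $R\ge C(n)$.

The closed cells cover $B_R(x)$, because $u$ vanishes on no ball. Lebesgue's covering theorem says that if finitely many closed sets cover a square and none meets two opposite sides, then three of them have a common point. So every two-dimensional square of side $2D$ in $B_R(x)$ contains a point where three cells meet. Slice a cube of side $2D$ into parallel squares. The projection of $\cS$ along the squares covers an $(n-2)$-dimensional face, and each square meets $B_r(\cS)$ in area at least $cr^2$. Since $B_R(x)$ contains $cR^n$ disjoint such cubes, both lower bounds follow.

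(c) Apply Theorem \ref{size} in the charts of Section \ref{reflect}. In the original scale, for $r\le\lambda_M^{-1/2}$, the set $\cS$ is covered by $C_\Omega\lambda_Mr^{2-n}$ balls of radius $r$. For larger $r$ we use $|\Omega|\le|\Omega|\lambda_Mr^2$. By (a), $\lambda_M\le C_\Omega N^{2/n}$ for large $N$. For the finitely many other $N$, the eigenvalue $\lambda_M$ is bounded by the minimum in \eqref{problem}. This gives the upper bounds. The lower bound follows from (a) and (b) in a fixed ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{freq} and the connectedness of $\Omega$, $u$ vanishes on no ball. So near each point a rescaling of $u$ lies in some $\cF(\Lambda)$, with constant coefficients. Define $\cS_m$ as in Proposition \ref{whitney}, and let $\cS_*$ be the rest of $\cS$. Then (i) follows from Propositions \ref{except} and \ref{higher}, (ii) from Propositions \ref{first} and \ref{whitney}, and (iv) from Proposition \ref{content}.

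For $m=3$ we have $\cW_0\subset\cT$, and $\cW_K=\cT_K$ for all $K\ge1$. At a point $x$ of frequency $3/2$ all blowups are cylinders of order $3$ by \cite{OV2}, so $E(x,t)\to0$. If $R(x,t)\to1$, the proof of Lemma \ref{neutral} would produce an element of $\cW_0\setminus\cT$. Hence $x\in\Gamma_3$. Case (B) of Proposition \ref{higher} cannot occur either, so $x\in\cS_3$. By \cite{OV2} these points form a $C^1$ manifold of dimension $n-2$. By (ii) it is locally contained in a smooth manifold of the same dimension, so it is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
A minimizing map is locally Lipschitz \cite{GS}. In coordinates let $A=\sqrt{\det g}\,g^{-1}$ and $V_k=0$, where $g$ is the metric. Inner variations give \eqref{stat}. As in \cite{CTV1}, \eqref{ineq} follows from two competitors with $\varphi\ge0$ and $t\downarrow0$. In the first, $u_k$ is replaced by $(u_k-t\varphi)^+$. In the second, $u_k$ is replaced by $(u_k-\sum_{j\ne k}u_j+t\varphi)^+$ and each other $u_j$ by $(u_j-t\varphi)^+$. Assertions (i) and (ii) now follow as above.

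For the example we adapt a familiar construction for scalar equations. Choose a smooth $f\ge0$ on $\R^{n-2}$ with zero set $F$ and $|\Delta f|\le1$. With $z=(z_1,z_2)$ put
\[
v=z_1z_2+f(y),\qquad A=I-\tfrac12\Delta f\,(e_{z_1}\otimes e_{z_2}+e_{z_2}\otimes e_{z_1}).
\]
Then $\dv(A\nabla v)=0$, so $v$ is harmonic for the metric $g=(\det A)^{1/(n-2)}A^{-1}$. Since $v\ge0$ on $\{z_1=0\}$, the map
\[
u=\big(v^+,\ v^-\mathbf 1_{\{z_1>0\}},\ v^-\mathbf 1_{\{z_1<0\}}\big)
\]
is locally Lipschitz with values in $\Sigma_3$. Any map $w$ into $\Sigma_3$ has the same energy as the function $w_1-w_2-w_3$, and $u_1-u_2-u_3=v$. Hence $u$ is minimizing.

At a zero with $z\ne0$ we have $\nabla v\ne0$. Only one of $u_2,u_3$ is present nearby, because $v<0$ forces $z_1z_2<0$. So such a zero is regular. The zeros with $z=0$ form $F\times\{0\}$, and all three phases meet at each of them.
\end{proof}

\end{document}
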